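# Martin's Maximum$^{++}$ in a $\mathbb P_{\max}$ extension of a model of determinacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We force the full axiom $\mathsf{MM}^{++}$ over a model of determinacy, using $\mathbb P_{\max}$ followed by a highly closed iteration. The extension also satisfies Woodin's axiom $(*)^{++}$. The ground model is a minimal Nairian model, and the main step is to show that in it every subset of every space $Z^\omega$ has a form of the Baire property. Combined with a consistency result announced by Sargsyan, this places $\mathsf{MM}^{++}$, and hence $\mathsf{PFA}$, below a Woodin limit of Woodin cardinals in consistency strength.

## 1. Introduction

Foreman, Magidor and Shelah [FMS] obtained $\mathsf{MM}^{++}$ from a supercompact cardinal. Woodin [W1] showed that $\mathbb P_{\max}$ forces its restriction $\mathsf{MM}^{++}(\mathfrak c)$ over models of $\mathsf{AD}_{\mathbb R}$ + "$\Theta$ is regular". Caicedo, Larson, Sargsyan, Schindler, Steel and Zeman [C+] added the failure of $\square(\omega_3)$. They asked whether $\mathsf{MM}^{++}(\mathfrak c^+)$, or even $\mathsf{PFA}(\mathfrak c^+)$, can hold in a $\mathbb P_{\max}$ extension of a determinacy model.

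Later work obtained further consequences and fragments of forcing axioms in this way.

- Larson and Sargsyan [LS], and then Blue, Larson and Sargsyan [BLS1, BLS2], forced failures of square at larger cardinals. In [BLS2] square fails everywhere in a $\mathsf{ZFC}$ extension of a *minimal Nairian model*.
- Schindler and Yasuda [SY] forced the bounded axiom $\mathsf{MM}^{*,++}_{\mathfrak c}$.
- Blue, Sargsyan and Trang forced $\mathsf{SRP}(\omega_3)$, as reported in [MS].

Whether $\mathsf{MM}$ itself can be forced over a determinacy model has remained open [BLS1, §1.2], [MS, §1].

A related problem concerns the axiom $(*)^{++}$. It says that $\mathcal P(\mathbb R)\subseteq L(\Gamma,\mathbb R)[G]$ for some $L(\Gamma,\mathbb R)\models\mathsf{AD}^+$ and some $\mathbb P_{\max}$-generic $G$. Asperó and Schindler [AS] proved that $\mathsf{MM}^{++}$ implies the weaker axiom $(*)$. Woodin [W2] showed that $(*)^{++}$ is equivalent to $(*)^+$ and fails in all previously known models of $\mathsf{MM}^{++}$. Its consistency with $\mathsf{MM}^{++}$ has also remained open.

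We answer these questions. Call a cardinal $\mu$ **rich** if it is a limit of Woodin cardinals and some inaccessible cardinal below $\mu$ is a limit of ${<}\mu$-strong cardinals. Let **(H)** be the theory

> $\mathsf{ZF}+\mathsf{AD}_{\mathbb R}$ + "$\Theta$ is regular" + $V=L(\mathcal P(\mathbb R))$ + $\mathsf{HPC}$ + "$\mathrm{HOD}$ has a rich measurable cardinal below $\Theta$".

Here $\mathsf{HPC}$ is Steel's Hod Pair Capturing. All clauses but the last form the standing hypothesis of [BLS2].

**Main Theorem.** *Assume (H). There is a minimal Nairian model $N$ with the following property. If $G*K$ is $N$-generic for $\mathbb P_{\max}$ followed by the iteration of [BLS2] that forces Choice, then*
$$N[G][K]\models \mathsf{ZFC}+\mathsf{MM}^{++}+(*)^{++}.$$

Since $N$ is a set, (H) proves the consistency of $\mathsf{ZFC}+\mathsf{MM}^{++}+(*)^{++}$.

Sargsyan has announced [BLS1, §1.6] that a Woodin limit of Woodin cardinals is equiconsistent with a determinacy model, satisfying the HOD analysis, in which some $\theta_{\alpha+1}$ is a limit of Woodin cardinals of HOD. In such a model $\theta_\alpha$ is the least ${<}\theta_{\alpha+1}$-strong cardinal of HOD. It is a limit of Solovay points and of rich measurables of HOD. By [C+, §2] and [St2], the sets of Wadge rank below $\theta_\alpha$ generate a model of (H).

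**Corollary.** *Granting Sargsyan's announced theorem, $\mathsf{ZFC}+\mathsf{MM}^{++}+(*)^{++}$ is strictly weaker in consistency strength than a Woodin limit of Woodin cardinals.*

The Main Theorem does not use that announcement. It uses basic $\mathbb P_{\max}$ theory and the results on hod pairs and Nairian models stated in Section 3. Some of the latter are at present available only as preprints.

**Outline.** Section 2 introduces a regularity principle $\mathsf{BP}^\infty$ and shows that it yields $\mathsf{MM}^{++}$ in the extension. The rest of the paper proves $\mathsf{BP}^\infty$ in a Nairian model. A suitable countable hull $Y$ of HOD has a canonical compression map $\flat_Y$. When this map is the identity, $Y$ correctly decides statements about its generic objects. A priori $\flat_Y$ depends on parts of HOD that the Nairian model cannot see. Theorem 7.2 shows that it does not.

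The principle $\mathsf{BP}^\infty$ is modelled on universal Baireness [FMW]. It is related to the weak comeagerness used by Woodin and in [MS], and to the measures studied in [GS]. Our use of direct limits to analyse countable hulls owes much to Neeman [Ne] and to Sargsyan's condensing sets.

## 2. From the Baire property to $\mathsf{MM}^{++}$

Work in $\mathsf{ZF}+\mathsf{DC}$. Let $X\prec V_\theta$ be countable and let $\mathbb B\in X$ be a poset. A filter on $\mathbb B\cap X$ is *$X$-generic* if it meets every dense subset of $\mathbb B$ that lies in $X$. A sequence $e\in Z^\omega$ is *$X$-generic* if its initial segments form an $X$-generic filter for $Z^{<\omega}$. In that case $\operatorname{ran}e=X\cap Z$.

**Definition 2.1.** $\mathsf{BP}^\infty$ states that for every set $Z$ and every $A\subseteq Z^\omega$ there are $U\subseteq Z^{<\omega}$, a limit ordinal $\theta$ and $p\in V_\theta$, with $Z\in V_\theta$, such that the following holds. Whenever $X\prec V_\theta$ is countable, $Z,p\in X$, and $e$ is $X$-generic,
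$$e\in A\iff\text{some initial segment of $e$ is in }U.$$

We may close $U$ under extensions. We may also increase $\theta$, by adding the old $\theta$ to $p$.

We use the usual lifting property of projections. Suppose $h:\mathbb A\to\mathbb B$ is a projection in $X$, $k$ is $X$-generic for $\mathbb B$, and $a\in X$ has $h(a)\in k$. Then $k$ is generated by the image of an $X$-generic filter containing $a$.

**Theorem 2.2.** *Let $N$ be a transitive model of $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}^++\mathsf{BP}^\infty$, and let $\mathbb Q$ be a definable class iteration in its $\mathbb P_{\max}$ extension. Assume:*

- **(F1)** *In $N$, every set is included in a transitive set $Z$, closed under pairs, with the following property. For arbitrarily large $\theta$, $V_\theta$ is closed under $Z$-sequences, and each element of $V_\theta$ lies in an elementary submodel of $V_\theta$ that includes $Z$ and is a surjective image of $Z$.*
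- **(F2)** *$\mathbb P_{\max}$ forces that the initial segments $\mathbb Q_\gamma$ are ${<}\omega_2$-directed closed, and that $\mathbb Q$ adds no $\omega_2$-sequences and forces $\mathsf{ZFC}$.*

*Then $\mathbb P_{\max}*\mathbb Q$ forces $\mathsf{MM}^{++}+(*)^{++}$ over $N$.*

We take generic filters in an outer model in which $N$ is countable. Call a poset $\mathbb B\in N$ *suitable* if each $b\in\mathbb B$ lies in an $N$-generic filter $L$ with the following property: $N[L]$ is contained in a transitive model of $\mathsf{ZFC}$ that has the same subsets of $\omega_1^N$ as $N[L]$ and in which $\omega_1^N$ is uncountable. Names for subsets of $\omega_1$ are taken to be subsets of $\omega_1\times\mathbb B$.

**Lemma 2.3.** *Let $\mathbb B$ be suitable. In $N$ there are $\theta$ and $p$ as follows. Call $(X,k)$ good if $X\prec V_\theta$ is countable, $p\in X$, and $k$ is $X$-generic for $\mathbb B$. Suppose $(X,k)$ is good and some condition in $k$ forces that $\dot S\in X$ is stationary in $\omega_1$. Then there is a good $(X^+,k^+)$ such that*

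- *$X\cup\{X\cap\omega_1\}\subseteq X^+$ and $k\subseteq k^+$;*
- *some condition in $k^+$ forces $X\cap\omega_1\in\dot S$.*

*Proof.* Work in $N$. Take $Z\supseteq\mathbb B\cup\omega_1$ as in (F1). Let $Z'=V_{\theta_0}$, where $\theta_0$ is a limit ordinal and $Z\in Z'$.

Say that $(\sigma,k)$ *extends into* $\dot S$ if there are a countable $X'\prec Z'$ and an $X'$-generic $k'\supseteq k$ such that $\sigma\cup\{\sigma\cap\omega_1\}\subseteq X'$ and some condition in $k'$ forces $\sigma\cap\omega_1\in\dot S$.

Define a projection $s\mapsto b(s)$ from $Z'^{<\omega}$ to $\mathbb B$. Let $b(s)=1$ if $|s|\le1$. For nonempty $s$, let $b(s^\frown x)=x$ if $x$ is a condition below $b(s)$, and let $b(s^\frown x)=b(s)$ otherwise. For $e\in Z'^\omega$, let $k(e)$ be the filter on $\mathbb B\cap\operatorname{ran}e$ generated by the conditions $b(e{\restriction}n)$. Apply $\mathsf{BP}^\infty$ to
$$A=\{e:(\operatorname{ran}e,k(e))\text{ extends into }e(0)\}.$$
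This gives $U,\theta,p$. We arrange that $U$ is closed under extensions, that $\theta$ is as in (F1), and that $p$ codes $U,Z,Z',\mathbb B$.

*Claim.* If $s(0)=\dot S$ and $b(s)$ forces that $\dot S$ is stationary, then $s$ has an extension in $U$.

Take $L\ni b(s)$ and a $\mathsf{ZFC}$ model witnessing suitability. The set $\dot S^L$ is stationary in that model. So the model has a countable $X\prec(V_\theta^N,\in,L)$ with $p,s\in X$ and $X\cap\omega_1\in\dot S^L$. A second such submodel, including $X\cup\{X\cap\omega_1\}$, shows that $(X\cap Z',L\cap X)$ extends into $\dot S$.

Now consider the tree, in $N$, of finite attempts to enumerate a good pair $(X,k)$ with $s\in X$ and $b(s)\in k$, together with witnesses that $(X\cap Z',k)$ extends into $\dot S$. The first move specifies an enumeration of the countable ordinal $X\cap\omega_1$. This tree has a branch in an outer model, so it has no rank function. By $\mathsf{DC}$ it has a branch in $N$. Lift the resulting $k$ to an $X$-generic $e\supseteq s$. Then $e\in A$, so $e$ meets $U$. This proves the Claim.

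Let $(X,k)$ and $\dot S$ be as in the lemma. Lift $k$ to an $X$-generic $e$ with $e(0)=\dot S$. By the Claim, $U$ is dense below some initial segment of $e$. So $e\in A$. Let $(X',k')$ witness this, and put
$$X^+=\{f(a):f\in X,\ \operatorname{dom}f=Z,\ a\in X'\cap Z\}.$$

We check that $X^+\prec V_\theta$. The set $X^+$ is closed under pairs, so suppose $V_\theta\models\exists y\,\varphi(y,f(a))$. By (F1) there is $g:Z\to V_\theta$ whose range contains a witness to each true statement $\exists y\,\varphi(y,f(u))$ with $u\in Z$. Such a $g$ belongs to $V_\theta$, so there is one in $X$. The relation
$$\{(u,v)\in Z^2:V_\theta\models\varphi(g(v),f(u))\}$$
belongs to $X\cap Z'\subseteq X'$. Hence $\varphi(g(v),f(a))$ holds for some $v\in X'\cap Z$, as required.

Functions in $X$ from $Z$ into $Z\cup\mathcal P(Z)$ belong to $X'$. Therefore $X^+\cap Z=X'\cap Z$ and $X^+\cap\mathcal P(Z)\subseteq X'$. So $k^+=k'$ is $X^+$-generic. ∎

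We need one fact about $\mathbb P_{\max}$, due to Woodin [W1, Chapters 4 and 9], [La, §5]. For $B\subseteq\omega_1$, let $F_B$ be the set of conditions $\langle(M,I),a\rangle$ that have an iteration $j:(M,I)\to(M^*,I^*)$ of length $\omega_1$ with $j(a)=B$ and $I^*=\mathrm{NS}_{\omega_1}\cap M^*$. If $G$ is generic over a model $N$ of $\mathsf{AD}^+$ and $B\in N[G]\setminus L(\mathbb R)$, then $F_B$ is $N$-generic and $N[F_B]=N[G]$.

*Proof of Theorem 2.2.* Let $W=N[G][K]$. Every set of reals in $W$ lies in $N[G]$ and has a name coded by a set of reals in $N$. So $(*)^{++}$ holds.

Suppose $\mathsf{MM}^{++}$ fails in $W$. Fix a counterexample: a stationary set preserving poset $\mathbb P$ on an ordinal, dense sets $D_\alpha$, and names $\tau_\alpha$ for stationary sets, for $\alpha<\omega_1$. Choose $\gamma$ so that these objects and $\mathcal P(\omega_1\times\mathbb P)^W$ lie in the $\mathbb P_{\max}*\mathbb Q_\gamma$ extension. Increasing $\gamma$, we may assume that some $c\in\mathbb P_{\max}*\mathbb Q_\gamma$ forces all of this, for fixed names. Then
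$$\mathbb B=\big((\mathbb P_{\max}*\mathbb Q_\gamma){\restriction}c\big)*\dot{\mathbb P}$$
is suitable. Apply Lemma 2.3, adding the fixed names to $p$.

In $W$, build a continuous increasing chain $\langle(X_\alpha,k_\alpha):\alpha<\omega_1\rangle$ of good pairs. Countable unions are good, because $W$ has no new $\omega$-sequences from $N$. For the successor steps, fix disjoint stationary sets $T_{\alpha,n}\subseteq\omega_1$. List as $\dot S_{\alpha,n}$ the names in $X_\alpha$ that some condition in $k_\alpha$ forces to be stationary. At a stage $\beta\in T_{\alpha,n}$ with $\alpha\le\beta$, apply the lemma to $\dot S_{\alpha,n}$. At the other stages apply it to the name for $\omega_1$.

Let $(X,k)$ be the union. Then $\omega_1\subseteq X$, the filter $k$ meets all dense sets in $X$, and $k\in N[G]$ by (F2). Write $\dot S^k$ for the set of $\beta$ that some condition in $k$ forces into $\dot S$. Since $X_\beta\cap\omega_1=\beta$ for club many $\beta$:

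> (†) If $\dot S\in X$ is forced to be stationary by a condition in $k$, then $\dot S^k$ is stationary.

Let $\dot A$ name the generic subset of $\omega_1$ added by $\mathbb P_{\max}$, and let $B=\dot A^k$. Let $\langle(M,I),a\rangle$ be the first coordinate of a condition in $k$. There is a name in $X$ for its iteration sending $a$ to $\dot A$. The filter $k$ decides each countable initial segment of this iteration. These segments form an iteration $j$ with $j(a)=B$.

Each $j(I)$-positive set of the last model has the form $j_{\beta,\omega_1}(x)$. It is the $k$-value of the corresponding name in $X$, and that name is forced to be stationary. By (†) the set is stationary. So $\langle(M,I),a\rangle\in F_B$. Also $\omega_1=\omega_1^{L[B,x]}$ for some real $x\in M$, so $B\notin L(\mathbb R)$. Thus $G'=F_B$ is $N$-generic and $N[G']=N[G]$.

Interpreted by $G'$, the second coordinates of the conditions in $k$ form a directed subset of $\mathbb Q_\gamma$ of size at most $\omega_1$. Let $K'$ be generic for $\mathbb Q$ below a lower bound of this set. In $N[G'][K']$ the third coordinates generate a filter on $\mathbb P$. This filter meets each $D_\alpha$, and by (†) it interprets each $\tau_\alpha$ as a stationary set. Since $c\in G'*K'$, this contradicts the choice of $c$. ∎

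## 3. Background on hod pairs and Nairian models

From now on assume (H).

A *pair* is a countable least branch hod pair whose premouse satisfies $\mathsf{ZFC}$. We suppress the strategy from the notation. Premice are Jensen indexed, and $\lambda(E)=i_E(\operatorname{crit}E)$. Normal trees use only extenders from the sequences of their models. Large cardinal properties in premice are understood to be witnessed by the extender sequence.

An *iterate* of $Q$ is the last model, with its tail strategy, of a countable normal tree on $Q$ whose main branch does not drop. An *embedding of pairs* is an elementary map along which the strategy of the target pulls back to the strategy of the source.

We use the following results.

**(P1) Pullbacks** [St1]. The pullback of a pair along an elementary map is a pair. Iteration maps and copy maps are embeddings of pairs.

**(P2) Comparison and Dodd–Jensen** [St1]. If $Q$ embeds into $R$, then $Q\le^*R$ in the mouse order. Countably many $\le^*$-equivalent pairs have a common iterate. Iteration maps are pointwise minimal, on ordinals, among embeddings of pairs. Hence each equivalence class has a direct limit, with maps $\pi_Q$. For every embedding $l:Q\to R$ within a class, $\pi_Q\le\pi_R\circ l$ on ordinals.

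**(P3) Full normalization and positionality** [SS, Sch, St2]. The last model of a finite stack of trees on $Q$, dropping or not, is the last model of a unique normal tree on $Q$. This tree is obtained by iterating $Q$ against that model. The tail strategy depends only on the model. So does the iteration map, when there is no drop.

**(P4) Coherence** [St1]. Let $\beta$ be inaccessible in $Q$. Trees on $Q|\beta$ lift to trees on $Q$ *based on* $Q|\beta$, and the strategies agree. If $E$ is a total extender on the $Q$-sequence and $\beta<\lambda(E)$, then $Q|\beta$ and $\operatorname{Ult}(Q,E)|\beta$ are the same pair. If $\beta$ is a cutpoint Woodin cardinal, then $\pi_Q$ extends $\pi_{Q|\beta}$.

**(P5) Generic interpretability** [St1]. In generic extensions of a pair by posets smaller than one of its Woodin cardinals, the strategies of its initial segments below that cardinal are uniformly definable on the countable trees of the extension.

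**(P6) HOD** [St1, St2]. $\mathrm{HOD}\cap V_\Theta$ is the universe of a hod premouse $\mathcal H$. Its cutpoint Woodin cardinals are $\theta_0$ and the $\theta_{\alpha+1}$. For each such cardinal $\eta$, $\mathcal H|\eta$ is the direct limit of an equivalence class of pairs.

We also use genericity iterations and the standard facts about comparison and the initial segment conditions [St1, ST, Z].

Call a total extender $E$ on the $Q$-sequence **closed** if $\operatorname{Ult}(Q,E)$ is closed under $\operatorname{crit}(E)$-sequences in $Q$. Normal measures are closed. Suppose $\kappa$ is strong past an inaccessible $\gamma>\kappa$. By the initial segment condition, there is an extender on the sequence with critical point $\kappa$ that is generated by $\gamma$ and has length between $\gamma$ and $\gamma^+$. This extender is closed.

The *Nairian model at $\xi$* is
$$N_\xi=L_\xi\Big(\mathcal H,\bigcup_{\alpha<\xi}\alpha^\omega\Big),$$
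regarded as a structure with a predicate for $\mathcal H|\xi$. Each of its elements is definable from a bounded $\omega$-sequence of ordinals. The **levels** below $\xi$ are $\omega$, the ${<}\xi$-strong cardinals of $\mathcal H$, and the limits of these.

**Fact 3.1** (Blue, Larson, Sargsyan). *Let $\beta$ be a cutpoint Woodin cardinal of $\mathcal H$. Suppose $\xi<\beta$ is the least inaccessible limit of ${<}\beta$-strong cardinals, and that $\xi$ is a limit of Woodin cardinals. Then $N_\xi$ is a minimal Nairian model, and:*

1. *$N_\xi\models\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}^+$.*
2. *If $\kappa<\kappa'$ are consecutive levels, then in $N_\xi$ every nonzero ordinal below $\kappa'$ is a surjective image of $\kappa^\omega$.*
3. *(F1) holds, and (F2) holds for their iteration forcing Choice.*

See [BLS1, §§8–10] for the model, [BLS2, Theorem 1.3] for item 2, and [BLS2, §2 and Theorem 8.7] for the forcing. The iteration is a full support iteration of collapses, beginning at $\Theta^{N_\xi}=\omega_3$. Property (F1) is immediate from the Reflection Principle and the Axiom of Harmony of [BLS2]: take $Z$ to be a successor level of their hierarchy, and $\theta$ the height of a later successor level. These notions are summarized in [MS, §2.4].

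## 4. Hulls and their compression maps

Let $\delta$ be the least rich measurable cardinal of $\mathcal H$. "Strong" now means ${<}\delta$-strong. Every strong cardinal is a limit of Woodin cardinals, since $\delta$ is. Let $\xi<\delta$ be the least inaccessible limit of strong cardinals, and put $N=N_\xi$. Below $\xi$, being strong is the same as being ${<}\xi$-strong.

Let $\eta_0$ be the least cutpoint Woodin cardinal above $\delta$. For $j=0,1$, let $\eta_{j+1}$ be the least cutpoint Woodin cardinal with infinitely many Woodin cardinals between it and $\eta_j$. Fix a pair with direct limit $\mathcal H|\eta_2$. For $j\le 2$, let $\mathcal F_j$ be the equivalence class of its initial segment corresponding to $\eta_j$.

We work mainly with $\mathcal F=\mathcal F_1$ and $M=\mathcal H|\eta_1$. Hulls are Skolem hulls in $M$ unless another structure is indicated. Write
$$[Q]=\operatorname{ran}\pi_Q,\qquad x^Q=\pi_Q^{-1}(x).$$

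### 4.1. Capturing

Let $\mathbb L_j$ be the least transitive model of $\mathsf{ZF}^-$ that contains $\mathbb R$ and the strategy of some member of $\mathcal F_j$. By (P1) and (P2), the choice of member does not matter, and $\mathcal F_j$ is definable in $\mathbb L_j$ from any member.

A **$j$-formula** is a statement of the form $\mathbb L_j\models\psi(\mathcal F_j,e)$ about an $\omega$-sequence $e$ of ordinals. We freely code countably many ordinals and sequences as one sequence. Truth in the structures $N_\gamma$, for $\gamma\le\xi$, is expressed by a $0$-formula.

**Lemma 4.1.** *Let $\varphi$ be a $j$-formula, where $j\le1$, and let $Q$ range over $\mathcal F_{j+1}$.*

(a) *There is a formula $\varphi^*$ with the following property. If $g$ is $Q$-generic for a poset in $Q|\delta^Q$, and $e\in Q[g]$ is a bounded $\omega$-sequence from $\delta^Q$, then*
$$\varphi(\pi_Q\circ e)\iff Q[g]\models\varphi^*(e).$$

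(b) *Let $\mu<\delta$, let $\nu$ be the least Woodin cardinal above $\mu$, and let $\nu'$ be the least inaccessible above $\nu$. There is $\tau\in\mathcal H|\nu'$, definable from $\mu$ in $\mathcal H|\eta_{j+1}$, with the following property. If $\mu\in[Q]$ and $e\in(\mu^Q)^\omega$, then the truth value of $\varphi(\pi_Q\circ e)$ is uniformly computed from $e$, $\mu^Q$, $\tau^Q$ and the pair $Q|\nu'^Q$.*

(c) *Suppose $\mu<\delta$ and a finite tuple $a$ of ordinals below $\delta$ lie in $[Q]$. If $\varphi(a,e)$ holds for some $e\in\mu^\omega$, then it holds for some $e\in([Q]\cap\mu)^\omega$.*

*Proof.* (a) Consider the symmetric collapse at the supremum of the first $\omega$ Woodin cardinals above $\eta_j^Q$. In it, use (P5) to define the strategy of $Q|\eta_j^Q$. From this strategy define $\mathbb L_j$, $\mathcal F_j$ and the direct limit map $\pi$. Let $\varphi^*(e)$ say that $\varphi(\pi\circ e)$ is forced to hold there.

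An $\mathbb R$-genericity iteration above $\eta_j^Q$ makes the true reals the reals of such a collapse. It lifts to $Q[g]$, and it changes neither $e$ nor the pair $Q|\eta_j^Q$. So $\varphi^*$ is correct.

(b) Let $\tau$ be the canonical $\operatorname{Col}(\omega,\nu)$-name for $\{e\in\mu^\omega:\varphi^*(e)\}$. Iterate $Q|\nu'^Q$ between $\mu^Q$ and $\nu^Q$ to make $e$ generic, and evaluate the image of $\tau^Q$. The iteration does not move $e$. So the answer is correct by (a).

(c) Some iterate of $Q$ has a generic extension containing a witness to $\varphi^*$. By elementarity $Q$ has one too. Apply (a). ∎

### 4.2. Full hulls

A **full hull** is a countable $Y\prec M$ that includes $[Q]$ for some $Q\in\mathcal F$. Let $k_Y:P_Y\to M$ be the inverse of its transitive collapse. Choose an iterate $S$ of $Q$ with $Y\subseteq[S]$, and give $P_Y$ the strategy pulled back from $S$. By (P1) and (P2), this strategy does not depend on the choices.

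We have embeddings of pairs $Q\to P_Y\to S$, so $P_Y\in\mathcal F$. Define the **compression map**
$$\flat_Y=\pi_{P_Y}\circ k_Y^{-1}:Y\to M.$$
It is elementary. Call $Y$ **stable** if $\flat_Y$ is the identity. The stable hulls are exactly the sets $[Q]$.

**Lemma 4.2.** *If $Y\subseteq Y'$ are full hulls and $x\in Y$ is an ordinal, then*
$$\flat_Y(x)\le\flat_{Y'}(x)\le x.$$
*Hence $\flat_Y$ fixes every stable subhull of $Y$ pointwise, and the union of a countable chain of stable hulls is stable.*

*Proof.* Apply (P2) to the embeddings $P_Y\to P_{Y'}\to S$, where $Y'\subseteq[S]$. ∎

The same definitions and lemma apply to $\mathcal F_2$.

**Lemma 4.3.** *Let $R$ be an iterate of $S\in\mathcal F$, and let $\mu\in[R]$ be a level. Some initial segment of the normal tree from $S$ to $R$ ends in an iterate $R'$ of $S$ such that*
$$\mu\in[R']=\operatorname{Hull}\big([S]\cup([R]\cap\mu)\big).$$
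*Moreover, $R$ is an iterate of $R'$ by a map that is the identity on $\mu^R+1$.*

We say that $R'$ is obtained by *cutting at $\mu$*.

*Proof.* We show that no extender $E$ used in the tree has $\kappa=\operatorname{crit}E\le\mu^R<\lambda(E)$. Suppose $E$ is such an extender. Then $\kappa$ is inaccessible in $R$, and $R|\kappa\prec R|\lambda(E)$. Since $\kappa<\xi^R$, it is not a limit of strong cardinals of $R$. As $\mu$ is a level, $R$ therefore has a strong cardinal $m$ with $\kappa\le m\le\mu^R$.

The cardinal $m$ is strong in $R|\lambda(E)$. By elementarity, $\kappa$ is a limit of cardinals that are strong in $R|\lambda(E)$. These are ${<}m$-strong, and hence strong in $R$. This is a contradiction.

So the tree consists of extenders with $\lambda(E)\le\mu^R$, followed by extenders with critical point above $\mu^R$. Let $R'$ be the last model of the first part. The second part is a tree on $R'$. The model $R'$ is generated by the image of $S$ together with $\mu^R$. ∎

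**Lemma 4.4.** *Let $Y\supseteq[Q]$ be a full hull, let $\lambda\in[Q]$ be a level, and let $\sigma\subseteq\lambda$ be countable. There is a countable $z\subseteq\lambda$ such that, for $Y'=\operatorname{Hull}(Y\cup z)$, the map $\flat_{Y'}$ extends $\flat_Y$ and $\sigma\subseteq\flat_{Y'}[z]$.*

*Proof.* Take an iterate $R$ of $P_Y$ with $\sigma\subseteq[R]$, cut at $\lambda$. Choose $S$ with $Y\subseteq[S]$, and copy the tree along the embedding $P_Y\to S$. This gives an iterate $S^*$ of $S$ and an embedding of pairs $c:R\to S^*$.

Let $Y'=\operatorname{ran}(\pi_{S^*}\circ c)$ and $z=Y'\cap\lambda$. Then $Y'=\operatorname{Hull}(Y\cup z)$, and $P_{Y'}=R$ as pairs. The inclusion $Y\subseteq Y'$ collapses to the iteration map $P_Y\to R$. Both conclusions follow. ∎

### 4.3. Commuting iterations

A *closed iteration* is a linear iteration by closed extenders that is a finite stack of countable normal trees. For a tree $\mathcal T$ that can be applied to $S$, write $S^{\mathcal T}$ for the last model.

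**Lemma 4.5.** *Let $Q$ be obtained from $S\in\mathcal F$ by a closed iteration with critical points at least $m$. Let $i:S\to S^*$ be the ultrapower map of an extender $D$ whose measures concentrate on $m^{<\omega}$.*

(a) *The copy of the iteration to $S^*$ has last model $\operatorname{Ult}(Q,D)$, and the copy map is the ultrapower map.*

(b) *Suppose $i$ is the iteration map of a tree $\mathcal T$ based on $S|\beta$. Suppose also that $\beta$ is inaccessible in $S$ and lies below $\lambda(E)$ for each $E$ used in the closed iteration. Then $Q^{\mathcal T}$ is the same pair as the last model of the copy. In particular it is an iterate of $S^{\mathcal T}$.*

*Proof.* (a) Consider one step, $Q=\operatorname{Ult}(S,E)$. Each element of $\operatorname{Ult}(S^*,i(E))$ has the form $i(f)(a)$, where $f:m^{<\omega}\to Q$ lies in $S$. By closure, $f\in Q$. This proves (a) for one step. The general case follows by induction, since ultrapowers by $D$ commute with the direct limits.

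(b) By (P4), $\mathcal T$ can be applied to $Q$, and its last model is then $\operatorname{Ult}(Q,D)$. By (a), two stacks on $S$ have this same last model. Apply (P3). ∎

**Lemma 4.6.** *Let $\mu\in[S]$ be a level, and let $Q$ be obtained from $S\in\mathcal F$ by a closed iteration with critical points above $\mu^S$.*

(a) *Let $R$ be an iterate of $Q$ and put $\sigma=[R]\cap\mu$. Let $S_\sigma$ and $Q_\sigma$ be obtained by cutting $S\to R$ and $Q\to R$ at $\mu$. Then $Q_\sigma$ is, as a pair, the last model of the copy of the closed iteration to $S_\sigma$. The copy map is the iteration map $Q\to Q_\sigma$.*

(b) *For countable $z\subseteq\mu$, the compression map of $\operatorname{Hull}([Q]\cup z)$ extends that of $\operatorname{Hull}([S]\cup z)$.*

*Proof.* (a) The models $S$ and $Q$ have the same subsets of $\mu^S$, and their iteration maps into $R$ agree on these. So $S_\sigma=\operatorname{Ult}(S,D)$ and $Q_\sigma=\operatorname{Ult}(Q,D)$ for the same extender $D$. Apply Lemma 4.5(a) and (P3).

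(b) Choose $R$ with $z\subseteq\sigma$. Put $Y=\operatorname{Hull}([S]\cup z)$ and $Y'=\operatorname{Hull}([Q]\cup z)$. The premice $P_Y$ and $P_{Y'}$ are the ultrapowers of $S$ and $Q$ by the same subextender of $D$. By Lemma 4.5(a), $P_{Y'}$ is the last model of the copy of the closed iteration to $P_Y$. The map of this copied iteration is induced by the inclusion $Y\subseteq Y'$.

Copy this iteration further along $P_Y\to S_\sigma$. The final copy map is the natural map $P_{Y'}\to Q_\sigma$. By (a) and (P1), the pullback strategy of $P_{Y'}$ is therefore its tail strategy as an iterate of $P_Y$. So $\flat_{Y'}$ extends $\flat_Y$. ∎

## 5. Iterating the measure on $\delta$

For $P\in\mathcal F$, let $P_\alpha$ be the $\alpha$-th iterate of $P$ by the order zero measure on $\delta^P$. The next lemma is the reason for choosing $\delta$ measurable and least.

**Lemma 5.1.** *Let $P\in\mathcal F$, and let $\sigma$ be a bounded countable subset of $\xi$. There are $\alpha<\omega_1$, an inaccessible $\beta<\delta^{P_\alpha}$ of $P_\alpha$, and a nondropping tree $\mathcal T$ based on $P_\alpha|\beta$, such that $\sigma\subseteq[P_\alpha^{\mathcal T}]$.*

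*Proof.* We begin with a claim.

*Claim.* Let $i:P\to S$ be an iteration map and put $\Omega=\delta^S$. Suppose $S=\operatorname{Hull}^S(\operatorname{ran}i\cup\Omega)$. Suppose also that $\operatorname{Hull}^S(\operatorname{ran}i\cup c)\cap\Omega=c$ for unboundedly many $c<\Omega$. Then the normal tree from $P$ to $S$ uses only extenders of length below $\Omega$.

Otherwise its main branch uses an extender $E$ with $\lambda(E)\ge\Omega$. The ordinal $\kappa=\operatorname{crit}E$ is not in $\operatorname{Hull}^S(\operatorname{ran}i\cup\kappa)$, so $\kappa<\Omega$. The range of $i$ contains $\Omega$ and misses $[\kappa,\lambda(E))$, so $\lambda(E)=\Omega$. Thus $S|\kappa\prec S|\Omega$, and $\kappa$ is rich in $S$.

Take $c\in(\kappa,\Omega)$ as in the hypothesis. Then $E{\restriction}c$ is a whole initial segment of $E$. By the initial segment condition its completion is on the $S$-sequence. So $\kappa<\delta^S$ is a rich measurable of $S$, contrary to the minimality of $\delta$. This proves the Claim.

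Take an iterate $Q$ of $P$ with $\sigma\subseteq[Q]$, cut at a level above $\sup\sigma$. Consider the premice of height $\omega_1$
$$A=\bigcup_{\alpha<\omega_1}P_\alpha|\delta^{P_\alpha},\qquad B=\bigcup_{\alpha<\omega_1}Q_\alpha|\delta^{Q_\alpha}.$$
By (P4) they inherit strategies for countable trees. Coiterate them by least disagreement for at most $\omega_1$ steps. At stage $\omega_1$, cofinal branches exist because $\omega_1$ is measurable.

By (P3), the countable initial segments of the models at countable stages are initial segments of models of normal trees on $P$. So every least disagreement is an extender disagreement.

Call a side *bounded* if its main branch does not drop and its branch embeddings send countable ordinals to countable ordinals. The usual termination argument for comparison shows that at least one side is bounded. Its last model $C$ has height $\omega_1$, and the last model of the other side agrees with $C$ below $\omega_1$.

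Apply the tree of a bounded side to the whole of $P_{\omega_1}$ or $Q_{\omega_1}$, as appropriate. The resulting model is generated by $\omega_1$ together with the countable image of $P$. Let $S_\Omega$ be the collapse of the hull of $\Omega$ and that image. For club many $\Omega<\omega_1$:

- $\delta^{P_\Omega}=\delta^{Q_\Omega}=\delta^{S_\Omega}=\Omega$ and $S_\Omega|\Omega=C|\Omega$;
- $S_\Omega$ is the iterate of $P_\Omega$ or $Q_\Omega$ by the part of the tree that uses extenders of length below $\Omega$;
- $S_\Omega$ satisfies the hypotheses of the Claim.

By the Claim and (P3), $S_\Omega$ is the last model of the tree $\mathcal W_\Omega$ obtained by iterating $P$ against $C|\Omega$.

We next show that both sides are bounded. Suppose one side is not. For club many $\Omega$, its model $K$ at stage $\Omega$ has the following properties:

- $K$ lies on the main branch, after all drops;
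- $K|\Omega=C|\Omega$, and all earlier extenders have length below $\Omega$;
- the next extender on the branch has critical point $\Omega$.

If the branch has not dropped, then $\Omega$ is a rich measurable of $K$. But $K$ is elementarily equivalent to $A$, which has none.

If the branch has dropped, then $K$ is unsound, so $K\ne S_\Omega$. By (P3), $K$ is the last model of a normal tree on $P$ that properly extends $\mathcal W_\Omega$. The main branch of that tree uses an extender of length above $\Omega$ at or after its last drop. But the extenders used from the last drop onward are determined by the embedding of the core of $K$ into $K$. In our coiteration they all have length below $\Omega$. This is again a contradiction.

So both sides are bounded, and they give the same model $S_\Omega$, namely the last model of $\mathcal W_\Omega$. This model is an iterate of $Q$, so $\sigma\subseteq[S_\Omega]$. It also equals $P_\Omega^{\mathcal T}$ for a tree $\mathcal T$ based on $P_\Omega|\Omega$. By Lemma 4.5(b), $P_{\Omega+1}^{\mathcal T}$ is an iterate of it. Take $\alpha=\Omega+1$ and $\beta=\Omega$. ∎

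## 6. The theory of $N$

Fact 3.1 does not apply directly to $N$, because $\delta$ is not a cutpoint Woodin cardinal. We transfer its first-order content.

**Proposition 6.1.** *$N$ is elementarily equivalent to a model of the kind described in Fact 3.1.*

*Proof.* Fix $P\in\mathcal F$, and let $\kappa$ be its least strong cardinal. No extender on the $P$-sequence overlaps $\kappa$. Let $\nu'$ be the least inaccessible of $P$ above the least Woodin cardinal above $\xi^P$.

For each Woodin cardinal $\beta\in(\nu',\delta^P)$ of $P$, let $E_\beta$ be the shortest extender on the sequence with critical point $\kappa$ and length above $\beta$. Put $P^\beta=\operatorname{Ult}(P,E_\beta)$.

We check that $\beta$ is a cutpoint of $P^\beta$. A superstrong cardinal is a rich measurable, so every extender $E$ of $P$ overlapping $\beta$ has $\lambda(E)>\beta$. No extender of $P^\beta$ overlaps $\lambda(E_\beta)$. So an extender $E$ overlapping $\beta$ in $P^\beta$ would be an extender of $P$ shorter than $E_\beta$, with critical point above $\kappa$. Then $\kappa$ would be ${<}\lambda(E)$-strong in $P|\operatorname{lh}E$, which contradicts the minimality of $E_\beta$.

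Thus Fact 3.1 applies to the model
$$N^\beta=N_{\pi_{P^\beta}(\xi^P)}.$$
By (P4), this model is built from the direct limit of the pair $P|\beta$.

Apply Lemma 4.1(b) in $P^\beta$ to the satisfaction relation of $N^\beta$, with bounded $\omega$-sequences as parameters. This gives a name $\tau_\beta\in P|\nu'$. The map $\beta\mapsto\tau_\beta$ is in $P$. So it has a constant value $\tau$ on a set $I\in P$ that is unbounded in $\delta^P$.

Let $A=\bigcup_{\alpha<\omega_1}P_\alpha|\delta^{P_\alpha}$, and let $J\subseteq\omega_1$ be the union of the images of $I$. By elementarity, each $\beta\in J$ gives a model $N^\beta$ as in Fact 3.1, built from the direct limit of $A|\beta$. Truth in all these models is computed from the same name $\tau$.

Let $\mathcal T$ be a nondropping tree on $A|\beta$ with last model $R$. Choose $\alpha$ with $\beta<\delta^{P_\alpha}$, and set
$$\rho_\beta(\pi_R(x))=\pi_{P_\alpha^{\mathcal T}}(x)\qquad(x<\xi^R).$$
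By Lemma 4.5(b), the value does not depend on $\alpha$. By (P2)–(P4), $\rho_\beta$ is a well-defined increasing map from the ordinals of $N^\beta$ into $\xi$. It preserves the predicate for $\mathcal H$.

Let $\beta<\beta'$ be in $J$. Every $\omega$-sequence of ordinals in $N^\beta$ has the form $\pi_R\circ e$ for some such $R$. The map $\rho_{\beta'}^{-1}\circ\rho_\beta$ sends it to $\pi_{R'}\circ e$, where $R'$ is the last model of $\mathcal T$ applied to $A|\beta'$. The truth values of $N^\beta\models\varphi(\pi_R\circ e)$ and $N^{\beta'}\models\varphi(\pi_{R'}\circ e)$ are computed from the same sequence $e$, the same initial segment of $R$, and the same image of $\tau$. So they agree. Hence $\rho_{\beta'}^{-1}\circ\rho_\beta$ extends to an elementary embedding $N^\beta\to N^{\beta'}$.

The direct limit of this $\omega_1$-chain is wellfounded. By Lemma 5.1, the maps $\rho_\beta$ identify its ordinals with $\xi$, and its $\omega$-sequences of ordinals with all bounded $\omega$-sequences from $\xi$. They identify its predicate with $\mathcal H|\xi$. The limit satisfies that every set is constructed from these. So it is $N$. ∎

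In particular, $N$ satisfies items 1 and 2 of Fact 3.1.

## 7. Compression is local

Call $\lambda<\xi$ a *closure point* if it is a limit of strong cardinals and, for every $\kappa<\lambda$, every subset of $\kappa^\omega$ in $N$ is definable in $N$ from an element of $\lambda^\omega$. Since $N\models\mathsf{ZF}$, closure points are unbounded in $\xi$.

Fix a closure point $\lambda$. Put $\lambda_0=\lambda$, let $\lambda_{n+1}$ be the least strong cardinal above $\lambda_n$, and let $\lambda_\omega=\sup_n\lambda_n$. Let $\Lambda<\xi$ be the least inaccessible above the least Woodin cardinal above $\lambda_\omega$. All these cardinals are definable in $M$ from $\lambda$.

The next lemma shows that closed iterations above $\lambda$ supply parameters for arbitrarily long prewellorderings below $\lambda$.

**Lemma 7.1.** *Let $P\in\mathcal F$ with $\lambda\in[P]$, and let $n<\omega$. Suppose $\kappa<\zeta<\kappa'<\lambda$, where $\kappa$ and $\kappa'$ are consecutive levels. Then there are:*

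- *an iterate $Q=\operatorname{Ult}(P_\alpha,E)$, where $\alpha<\omega_1$ and $E$ is closed with critical point $\lambda_{n+1}^{P_\alpha}$;*
- *sequences $w\in([Q]\cap\lambda_{n+1})^\omega$ and $b\in\zeta^\omega$;*
- *a $0$-formula $\varphi$,*

*such that $\varphi(w,b,\cdot,\cdot)$ defines a prewellordering of $\kappa^\omega$ of length greater than $\zeta$.*

*Proof.* **Step 1: the iterate $Q$.** By Lemma 5.1, $\kappa,\zeta\in[P_\alpha^{\mathcal T}]$ for some tree $\mathcal T$ based on some $P_\alpha|\bar\beta$. We may assume that $\mathcal T$ has been cut at $\lambda$, and that $\bar\beta>\xi^{P_\alpha}$.

Choose inaccessibles $\bar\beta<\bar\gamma_1<\bar\gamma_2<\bar\gamma_3<\delta^{P_\alpha}$ of $P_\alpha$. Let $E$ be a closed extender with critical point $\lambda_{n+1}^{P_\alpha}$, generated by $\bar\gamma_3$. Put $Q=\operatorname{Ult}(P_\alpha,E)$. By Lemma 4.5(b), $\kappa,\zeta\in[Q^{\mathcal T}]$.

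Let $\beta,\gamma_1,\gamma_2$ be the images of $\bar\beta,\bar\gamma_1,\bar\gamma_2$ under $\pi_Q$. They are below $\lambda_{n+1}$. Let $w$ enumerate $[Q]\cap(\gamma_2+1)$.

**Step 2: a prewellordering.** Let $S$ be obtained by cutting $Q\to Q^{\mathcal T}$ at $\kappa$. Then $\kappa,\kappa'\in[S]$, and
$$[S]=\operatorname{Hull}([Q]\cup\sigma_0),\qquad\text{where }\sigma_0=[S]\cap\kappa.$$

Both $S$ and $Q^{\mathcal T}$ arise from trees based on $Q|\beta^Q$. Comparing their initial segments at $\beta$ gives a tree $\mathcal U$ based on $S|\beta^S$ with $\zeta\in[S^{\mathcal U}]$. We may assume that $\mathcal U$ has been cut at $\kappa'$. Let $j:S\to S^{\mathcal U}$ be its iteration map.

Let $E'$ be a closed extender of $S$ with critical point $\kappa'^S$, generated by $\gamma_1^S$. Put
$$S'=\operatorname{Ult}(S,E'),\qquad\gamma=\pi_{S'}(\operatorname{crit}E').$$
Then $\gamma<\kappa'$.

By Lemma 4.5, $(S')^{\mathcal U}=\operatorname{Ult}(S^{\mathcal U},j(E'))$, and the iteration map from $S'$ to this pair is $j{\restriction}S'$. The preimage of $\zeta$ in $S^{\mathcal U}$ lies below $j(\operatorname{crit}E')$, so $j(E')$ does not move it. Applying the direct limit map of $(S')^{\mathcal U}$ gives $\zeta<\gamma$.

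By item 2 of Fact 3.1, $N$ has a prewellordering of $\kappa^\omega$ of length $\gamma$. It is definable from an element of $\lambda^\omega$. By Lemma 4.1(c), there is $e\in(\lambda^{S'})^\omega$ such that $\pi_{S'}\circ e$ defines such a prewellordering $\preceq$ in $N$.

**Step 3: defining $\preceq$ from $w$.** Apply Lemma 4.1(b), with $\mu=\lambda$, to the formula defining $\preceq$. Let $\tau$ be the resulting name. The initial segment of $S'$ needed for this computation lies below $\gamma_2^S$. Let $b\in\zeta^\omega$ code $\kappa$, $\sigma_0$, and the hereditarily countable objects $E'$, $e$, $\lambda^{S'}$ and $\tau^{S'}$.

Let $R$ be any iterate of $S'$ and put $\sigma=[R]\cap\kappa$. Form $S_\sigma$ and $S'_\sigma$ as in Lemma 4.6(a), and let $i:S\to S_\sigma$ be the iteration map.

The pair $S_\sigma|i(\gamma_2^S)$ is the collapse of the hull of $([Q]\cap\gamma_2)\cup\sigma$ in $\mathcal H|\gamma_2$, with its pullback strategy. So this pair and the map $i{\restriction}(S|\gamma_2^S)$ are definable in $\mathbb L_0$ from $\mathcal F_0,w,b,\sigma$.

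By Lemma 4.6(a), $S'_\sigma=\operatorname{Ult}(S_\sigma,i(E'))$ as a pair, and the iteration map $S'\to S'_\sigma$ is $i{\restriction}S'$. So the same data determine the pair $S'_\sigma|i(\gamma_2^S)$, the sequence $i\circ e$, and the name $i(\tau^{S'})$. For $x,y\in\sigma^\omega$, they also determine the preimages of $x$ and $y$ in $S'_\sigma$, by collapsing $\sigma$. By Lemma 4.1(b), they therefore compute whether $x\preceq y$.

Any two members of $\mathcal F_0$ have a common iterate. Consequently $x\preceq y$ holds exactly when there is $R_0\in\mathcal F_0$ such that, for every iterate $R$ of $R_0$, this computation with $\sigma=[R]\cap\kappa$ answers yes. This is a $0$-formula in $w,b,x,y$. ∎

A **configuration** is a triple $(q_1,q_2,z)$ such that:

- $q_1$ and $q_2$ are stable hulls containing $\lambda$;
- $z$ is a countable subset of $\lambda_n$ for some $n<\omega$;
- the full hulls $Y_i=\operatorname{Hull}(q_i\cup z)$ satisfy $Y_1\cap\mathcal H|\Lambda=Y_2\cap\mathcal H|\Lambda$.

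Write $\flat_i$ for $\flat_{Y_i}$.

Adding a countable subset of some $\lambda_m$ to $z$ gives another configuration. Indeed, since $\Lambda$ is inaccessible, each new element of $\mathcal H|\Lambda$ is a value, at new ordinals, of a function in $Y_i\cap\mathcal H|\Lambda$.

**Theorem 7.2.** *In every configuration, $\flat_1$ and $\flat_2$ agree on the ordinals below $\lambda$.*

*Proof.* In any configuration, $P_{Y_1}$ and $P_{Y_2}$ have the same initial segment at $\Lambda$, with the same pullback strategy. The names given by Lemma 4.1(b) for $\mu=\lambda_\omega$ lie in $q_1\cap q_2$. So they have the same preimages in these two pairs. Hence, for every $0$-formula $\varphi$ and every $e\in(Y_1\cap\lambda_\omega)^\omega$,
$$\varphi(\flat_1\circ e)\iff\varphi(\flat_2\circ e).\tag{1}$$

Suppose the theorem fails. Let $\zeta$ be the least value of $\min(\flat_1(x),\flat_2(x))$, taken over all configurations and all $x<\lambda$ at which the two maps differ. Then in every configuration, for $y\in Y_1\cap\lambda$,
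$$\min(\flat_1(y),\flat_2(y))<\zeta\ \Longrightarrow\ \flat_1(y)=\flat_2(y).\tag{2}$$

*Claim.* In any configuration, if $w\in(q_1\cap\lambda_\omega)^\omega$, then $w$ and $\flat_2\circ w$ satisfy the same $0$-formulas with parameters from $\zeta^\omega$.

To see this, let $b\in\zeta^\omega$. Apply Lemma 4.4 to $Y_2$. This enlarges $z$ so that the new map $\flat_2'$ extends $\flat_2$, and $b=\flat_2'\circ b'$ for some sequence $b'$ below $\lambda$. By (2), $\flat_1'\circ b'=b$ as well. Since $q_1$ is stable, $\flat_1'\circ w=w$. Now apply (1) to $(w,b')$ in the enlarged configuration. This proves the Claim.

By symmetry, fix a configuration and $x<\lambda$ with
$$\flat_1(x)=\zeta<\flat_2(x).\tag{3}$$
If we enlarge both hulls without changing $\flat_1(x)$, then (3) persists, by Lemma 4.2. Let $\kappa$ be the largest level that is at most $\zeta$.

*Case 1: $\kappa<\zeta$.* Let $q_1=[P]$ and $z\subseteq\lambda_n$. Take $Q,w,b,\varphi$ from Lemma 7.1. Replace $q_1$ by $[Q]$, and replace $z$ by $z\cup([Q]\cap\lambda_{n+1})$.

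This is again a configuration, because $[Q]\cap\mathcal H|\Lambda$ is generated by $[P]\cap\mathcal H|\Lambda$ and $[Q]\cap\lambda_{n+1}$. By Lemma 4.6(b), with $\mu=\lambda_n$, the value $\flat_1(x)$ is unchanged.

Choose $y\in\kappa^\omega$ of rank $\zeta$ in the prewellordering defined by $\varphi(w,b,\cdot,\cdot)$. Apply Lemma 4.4 to $Y_1$, so that $\kappa$ and all entries of $b$ and $y$ lie in the range of $\flat_1$. These ordinals are below $\zeta$. So by (2), $\flat_2$ takes the same values at their preimages.

Since $\flat_1\circ w=w$, equivalence (1) shows that $\flat_2(x)$ is the rank of $y$ in the prewellordering of $\kappa^\omega$ defined by $\varphi(\flat_2\circ w,b,\cdot,\cdot)$. By the Claim, this is the same prewellordering as before. So $\flat_2(x)=\zeta$, contrary to (3).

*Case 2: $\kappa=\zeta$.* By Lemma 4.3, $\zeta=f(a)$ for some $f\in q_1$ and some finite tuple $a$ from $\zeta$. We may assume $f:\lambda^{<\omega}\to\lambda$. Then $f$ is coded by its position in the canonical wellorder of $\mathcal H$, which is an ordinal in $q_1\cap\lambda_1$.

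Apply Lemma 4.4 to $Y_1$, so that $a=\flat_1(a')$ for some $a'$. Then $x=f(a')$. By (2), $\flat_2(a')=a$. Put $\zeta'=\flat_2(x)=\flat_2(f)(a)$. By the Claim, $\zeta$ and $\zeta'$ satisfy the same $0$-formulas with parameters below $\zeta$.

Clearly $\zeta\ne\omega$. If $\zeta$ is a successor level, it is definable from the preceding level, so $\zeta'=\zeta$. Otherwise $\zeta<\xi$ is a limit of strong cardinals, so it is singular in $\mathcal H$. Consider the $\mathcal H$-least cofinal map from its $\mathcal H$-cofinality into $\zeta$. The domain and all values of this map are ordinals below $\zeta$. So the corresponding map for $\zeta'$ has the same domain and the same values. Again $\zeta'=\zeta$, contrary to (3). ∎

## 8. The Baire property in $N$

The first lemma is a Vopěnka argument.

**Lemma 8.1.** *Let $\alpha<\xi$ and $Z=\alpha^\omega$. There are $\chi<\xi$ and $p\in N$ with the following property. For each $j\le1$ and each $j$-formula $\varphi$, there is $U\subseteq Z^{<\omega}$ in $N$, closed under extensions, such that*
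$$\varphi(\alpha,e)\iff\text{some initial segment of $e$ is in }U$$
*whenever:*

- *$\theta<\xi$ is a large limit ordinal, $X\prec V_\theta^N$ is countable, and $p\in X$;*
- *$X\cap\chi=[Q]\cap\chi$ for some $Q\in\mathcal F_{j+1}$;*
- *$e\in Z^\omega$ is $X$-generic.*

*Proof.* Consider the nonempty regular open subsets of $Z^{<\omega}$ that are ordinal definable in $N$, with its predicate for $\mathcal H$. Order them by inclusion. The definability order gives an isomorphic poset $\mathbb A$ on an ordinal, and an isomorphism $\iota$ from $\mathbb A$ to this family. The poset $\mathbb A$ is ordinal definable in $V$, so $\mathbb A\in\mathcal H|\xi$.

The sets $\{s:s(n)(m)=\gamma\}$ give an $\mathbb A$-name $\dot e\in\mathcal H|\xi$ for the generic sequence. Let $\chi<\xi$ be an inaccessible of $\mathcal H$ above $\alpha,\mathbb A,\dot e$. Let $p$ code these objects, $\iota$, and $\mathcal H|\chi$. Put
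$$U_0=\{a\in\mathbb A:\mathcal H|\eta_{j+1}\models a\Vdash\varphi^*(\alpha,\dot e)\},\qquad U=\bigcup\iota[U_0].$$
Then $U_0\in\mathcal H|\chi$, so $U\in N$.

Let $X,Q,e$ be as in the statement. Then $X$ and $[Q]$ have the same intersection with $\mathcal H|\chi$, and this intersection contains $U_0$. If $D\in\mathcal H$ is dense in $\mathbb A$, then $\bigcup\iota[D]$ is dense in $Z^{<\omega}$. Otherwise the conditions incompatible with it would form an ordinal definable regular open set disjoint from it. Therefore
$$g=\{a\in\mathbb A\cap X:\exists n\ (e{\restriction}n\in\iota(a))\}$$
pulls back under $\pi_Q$ to a $Q$-generic filter. This filter interprets $\dot e^Q$ as the pointwise preimage of $e$.

By Lemma 4.1(a), $\varphi(\alpha,e)$ holds exactly when $g$ meets $U_0$. By the elementarity of $X$, this happens exactly when $e$ meets $U$. ∎

**Corollary 8.2.** *For every $\alpha<\xi$ and every $1$-formula $\varphi$, the set $\{z\in\alpha^\omega:\varphi(\alpha,z)\}$ is in $N$.*

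*Proof.* Apply Lemma 8.1 to the formula $\varphi(\alpha,e(0))$. Given $z$, interleave a chain of countable elementary submodels of $V_\theta^N$ with a chain of stable hulls for $\mathcal F_2$. By Lemma 4.2, this gives an $X$ as in Lemma 8.1 with $z,U\in X$.

If $\varphi(\alpha,z)$ holds, then every $X$-generic $e$ with $e(0)=z$ meets $U$. If it fails, then none does. By elementarity, $\varphi(\alpha,z)$ holds exactly when $U$ is dense below $\langle z\rangle$. ∎

**Theorem 8.3.** *$N\models\mathsf{BP}^\infty$.*

*Proof.* Let $A\subseteq Z^\omega$ be in $N$. For large $\alpha$ there is a surjection $h:\alpha^\omega\to Z$ such that $h$ and $A$ are definable in $N$ from $\alpha$ and some $s\in\alpha^\omega$. The map $h$ induces a projection of the collapse posets. By the lifting property, the image under $h$ of a witness $U$ for $\{e:h\circ e\in A\}$ is a witness for $A$. So we may assume that $Z=\alpha^\omega$ and that
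$$A=\{e:\varphi(\alpha,\langle s\rangle^\frown e)\}$$
for a $0$-formula $\varphi$.

Take $\chi,p,U$ from Lemma 8.1. Choose a closure point $\lambda\ge\chi$, and define $\Lambda$ as in Section 7. Choose $P\in\mathcal F$ with $\lambda\in[P]$, and let $p_0=[P]\cap\Lambda$. This is a bounded countable set of ordinals, so $p_0\in N$. By Corollary 8.2, $N$ also contains
$$\mathcal C=\{[Q]\cap\Lambda:Q\in\mathcal F,\ \lambda\in[Q]\}.$$

Let $X\prec V_\theta^N$ be any countable model containing $p,s,\lambda,p_0,\mathcal C$ and $\mathcal H|\Lambda$. Put
$$Y=\operatorname{Hull}\big([P]\cup(X\cap\lambda)\big).$$
Each ordinal in $Y\cap\lambda$ has the form $f(a)$, where $f\in[P]\cap\mathcal H|\Lambda\subseteq X$ and $a$ is a finite tuple from $X\cap\lambda$. So $Y\cap\lambda=X\cap\lambda$.

We show that $Y$ is stable. Let $\zeta\in X\cap\lambda$. There is $t\in\mathcal C$ such that
$$\zeta\in t=\Lambda\cap\operatorname{Hull}^{\mathcal H|\Lambda}\big(p_0\cup(t\cap\lambda)\big).$$
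To get one, take an iterate $R$ of $P$ with $\zeta\in[R]$, cut at $\lambda$, and let $t=[R]\cap\Lambda$. By elementarity there is such a $t$ in $X$, and then $t\subseteq X$. Write $t=[Q]\cap\Lambda$, where $Q\in\mathcal F$ and $\lambda\in[Q]$.

The pair $Q$ need not be an iterate of $P$. However, $([P],[Q],t\cap\lambda)$ is a configuration, and its second hull is the stable hull $[Q]$. By Theorem 7.2, the compression map of its first hull fixes $\zeta$. That first hull is included in $Y$. So $\flat_Y(\zeta)=\zeta$, by Lemma 4.2.

Thus $\flat_Y$ fixes $[P]\cup(X\cap\lambda)$, which generates $Y$. So $Y$ is stable, and Lemma 8.1 applies to $X$. If $e$ is $X$-generic, then so is $\langle s\rangle^\frown e$. Hence $\{u:\langle s\rangle^\frown u\in U\}$ witnesses $\mathsf{BP}^\infty$ for $A$. ∎

*Proof of the Main Theorem.* The principle $\mathsf{BP}^\infty$ is a first-order sentence. By Theorem 8.3 and Proposition 6.1, it holds in a minimal Nairian model as in Fact 3.1. That model satisfies all the hypotheses of Theorem 2.2. ∎

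**What remains open.** We have not determined the exact consistency strength of $\mathsf{MM}^{++}$. Our extension has no Woodin cardinals [BLS2, §1], so we do not settle whether $\mathsf{MM}^{++}+(*)^{++}$ is consistent with a proper class of them. We have proved $\mathsf{BP}^\infty$ for the minimal Nairian models given by Proposition 6.1, and not for every Nairian model.
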